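\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{Def}{Definition}[section]

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\d{\partial}
\def\om{\omega}
\def\ga{\gamma}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\rk{{\rm rank\,}}
\def\abs#1{\left\vert#1\right\vert}
\def\scal#1#2{\langle #1,#2\rangle}

\title{Dynamical complexity and the blocking of geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A closed Riemannian manifold is secure when the geodesics joining any two points can be intercepted by finitely many point obstacles. Burns--Gutkin and Lafont--Schmidt conjectured that secure manifolds are flat. We first prove the conjecture in every dimension for integrable geodesic flows whose complexity index (or polynomial entropy) is maximal on a dense family of domains fibered by invariant tori. For an analytic metric, one such domain is enough. We then prove the conjecture for all smooth closed surfaces, where the sphere and the projective plane were the remaining cases. More precisely, every non-flat closed surface has a pair of points for which the number of obstacles needed to block the geodesics of length at most $T$ grows at least linearly with $T$.
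\end{abstract}

\tableofcontents

\section{Introduction}

Infinitely many geodesics join two given points of a flat $n$-torus, but their midpoints occupy only $2^n$ positions. Finitely many point obstacles therefore hide one point from the other. A closed Riemannian manifold in which this can be done for every pair of points is called {\em secure}. All closed flat manifolds are secure \cite{GS}. Burns and Gutkin \cite{BuG} and Lafont and Schmidt \cite{LS} conjectured that there are no others.

The main general tool for this question has been the topological entropy. It vanishes when the number of obstacles is bounded independently of the pair, and positive entropy excludes security when there are no conjugate points \cite{BuG,LS}. Such criteria cannot detect integrable geodesic flows, whose entropy is zero in the analytic case \cite{CJ,LLZ}. The conjecture is known for locally symmetric spaces \cite{GS}, in nonpositive curvature \cite{LS}, and for generic metrics \cite{GK}. Bangert and Gutkin \cite{BaG} proved it for surfaces of positive genus. They use minimizing geodesics in the universal cover, a tool which is not available on the sphere. To our knowledge the sphere and the projective plane had remained open; see \cite{GL} for examples of insecure analytic metrics.

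Marco \cite{M} showed that systems with zero entropy can be told apart by polynomial growth rates, which record how neighbouring invariant tori drift away from one another. This drift also appears in our treatment of the blocking problem for integrable flows. We recall the relevant notions and then describe our results.

\vskip2mm
{\bf 1. Blocking.} Throughout, $(M,g)$ is a closed connected $C^\infty$ Riemannian manifold of dimension $n\geq2$, and $\pi:SM\to M$ is its unit tangent bundle. A {\em chord} from $x$ to $y$ is a unit speed geodesic $\ga:[0,\ell]\to M$, with $\ell>0$, $\ga(0)=x$ and $\ga(\ell)=y$. It is {\em connecting} if it meets neither $x$ nor $y$ at an interior time. The pair $(x,y)$ is {\em secure} if some finite subset of $M\setminus\{x,y\}$ meets every connecting chord. The manifold is secure if all its pairs are.

Let $n_T(x,y)$ be the number of chords of length at most $T$. Let $b_T(x,y)$ be the least cardinality of a subset of $M\setminus\{x,y\}$ which meets all the connecting ones. Both numbers may be infinite.

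\vskip2mm
{\bf 2. The complexity index.} Let $\varphi$ be a continuous map of a compact metric space. Let $G_N(\eps)$ be the number of $\eps$-balls needed to cover the space for the distance $\max_{0\leq j<N}d(\varphi^jx,\varphi^jy)$. The complexity index of \cite{M} is
$$
{\rm C}(\varphi)=\lim_{\eps\to0}\ \limsup_{N\to\infty}\frac{\log G_N(\eps)}{\log N}.
$$
For a map $(\theta,r)\mapsto(\theta+\om(r),r)$ in action-angle form, it equals the maximal rank of $d\om$ \cite[\S2.5]{M}. The reason is that nearby orbits separate at linear speed in exactly $\rk d\om$ directions. We use this rank and this mechanism in Section 3.

By analogy, we define the {\em blocking index}
$$
{\rm B}(M)=\sup_{x,y}\ \limsup_{T\to\infty}\frac{\log \max(1,b_T(x,y))}{\log T}.
$$
It vanishes when $M$ is secure.

\vskip2mm
{\bf 3. Organization and main results.} In Section 2 we show that an obstacle shared by several chords of a generic pair $(x,y)$ extends to a smooth function $z(x,y)$. We call it a blocking map.

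Section 3 deals with domains of $SM$ fibered by invariant $k$-tori. The complexity index of such a domain is at most $k-1$, and we study the case of equality. If $k<n$, resonant tori produce infinitely many closed geodesics of bounded length through one point, which cannot happen in a secure manifold. If $k=n$, the linear drift forces the partial maps $x\mapsto z$ and $y\mapsto z$ to be homotheties whose ratios add up to $1$. The curvature at the obstacle is then at least four times the curvature at one of the two ends. This proves the conjecture when such domains are dense, and for analytic metrics as soon as one of them exists (Theorem~\ref{thm:int}).

In Section 4 we remove every dynamical assumption in dimension two. There, four chords through a common obstacle already force the curvature to be locally constant. It follows that {\em a closed surface is secure if and only if it is flat}, and that ${\rm B}(M)\geq1$ for every non-flat closed surface (Theorem~\ref{thm:surf}).

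The local argument of Section 4 comes from web geometry. It starts from the classical fact that four foliations of a surface determine a projective structure (see \cite{BB}). The halving of chords in Lemma~\ref{lem:focus} and in the hyperbolic case is the argument of \cite{BuG,LS}. We do not prove the conjecture for arbitrary metrics in dimension $n\geq3$.

\section{Blocking maps}

In this section we dispose of the manifolds in which infinitely many chords of bounded length join two points. For the others, we describe how a shared obstacle moves with the endpoints.

\subsection{Unfocused manifolds}

\begin{Def}
The manifold $M$ is {\em unfocused} if $n_T(x,y)<\infty$ for all $x$, $y$ and $T$.
\end{Def}

\begin{lemma}\label{lem:focus}
If $b_T(x,y)<\infty$ for all $x$, $y$ and $T$, then $M$ is unfocused. In particular, secure manifolds are unfocused.
\end{lemma}

\begin{proof}
Suppose that infinitely many chords of length at most $T$ join $x$ to $y$. A geodesic passes through a given point only finitely many times in a bounded time interval. We may therefore assume that these chords have distinct initial vectors and distinct final vectors.

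Infinitely many of them pass through one point $z$ at an interior time. Indeed, either infinitely many are not connecting, and we take $z\in\{x,y\}$, or we take $z$ in a finite blocking set. Cutting at $z$ gives infinitely many distinct chords from $x$ to $z$, and infinitely many from $z$ to $y$. One of these two families has infinitely many members of length at most $T/2$.

By iteration, some pair is joined by infinitely many chords shorter than the injectivity radius. This is absurd.
\end{proof}

\subsection{Definition and main properties}

For a nonzero vector $\xi\in TM$, set $\mathcal E(\xi)=(\pi(\xi),\exp\xi)$. A chord $\ga$ of length $\ell$ is {\em non-degenerate} if $\ell\dot\ga(0)$ is a regular point of $\mathcal E$, that is, if its ends are not conjugate. Cover the regular points by countably many open sets on which $\mathcal E$ is a diffeomorphism, and call the inverse maps {\em branches}.

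A branch $\xi$ assigns to each pair in an open subset of $M\times M$ the geodesic $s\mapsto\exp(s\,\xi(x,y))$, $0\leq s\leq1$. An {\em arc} is a branch together with a compact subinterval of $]0,1[$ with rational ends, to which $s$ is restricted. There are countably many arcs.

Given two arcs, consider the pairs $(x,y)$ with the following two properties:
\begin{itemize}
\item the arcs meet for exactly one couple of parameters, and these are interior to the two intervals;
\item the two chords have distinct tangent lines at $x$, at $y$, and at the meeting point.
\end{itemize}
On the interior of this set of pairs, the meeting point $z(x,y)$ and its two parameters are smooth functions. They are continuous by compactness and uniqueness. To see that they are smooth, project a chart linearly onto a plane in which the two tangent lines remain distinct, and apply the implicit function theorem.

\begin{Def}
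A map $z$ obtained in this way is a {\em blocking map}. We write
$$
P=\d_xz:T_xM\to T_zM,\qquad Q=\d_yz:T_yM\to T_zM .
$$
A branch is {\em carried} by $z$ on an open set of pairs if its chord passes through $z(x,y)$ at a time $t(x,y)\in\,]0,\ell(x,y)[$ which depends smoothly on the pair.
\end{Def}

There are countably many blocking maps, and each carries the two branches which define it. For a carried chord we denote by $v$, $w$, $u$ its unit tangent vectors at $x$, $z$, $y$.

\begin{lemma}\label{lem:carry}
Let $\ga$ be the chord at $(x,y)$ of a branch carried by $z$ near $(x,y)$.

\noindent (i) The map $z(\cdot,y)$ sends the germ of $\ga$ at $x$ into the germ of $\ga$ at $z$. The same holds for $z(x,\cdot)$ and the germ of $\ga$ at $y$. In particular $Pv$ and $Qu$ are multiples of $w$.

\noindent (ii) Every normal Jacobi field $J$ along $\ga$ satisfies
\begin{equation}\label{eq:jac}
J(t)\equiv PJ(0)+QJ(\ell)\pmod{\R w}.
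\end{equation}
\end{lemma}

\begin{proof}
When an endpoint slides along $\ga$, the branch gives a segment of the same geodesic. This proves (i).

For (ii), move $(x,y)$ with velocity $(J(0),J(\ell))$. Since $\ga$ is non-degenerate, the normal part of the resulting variation of chords is $J$. The velocity of $z$ is therefore $J(t)$ plus a multiple of $w$.
\end{proof}

\begin{lemma}\label{lem:inv}
If $M$ is unfocused, then for each blocking map the set where $P$ or $Q$ is not invertible is nowhere dense.
\end{lemma}

\begin{proof}
This set is closed in the domain of $z$. Suppose that $P$ is singular on an open set. On a smaller open set its rank is constant. So there are a point $y$ and a regular curve $x(\sigma)$ along which $z(x(\sigma),y)$ is constant.

The vector $x'(0)$ is not tangent to both of the chords which define $z$; choose one to which it is not tangent. This chord is non-degenerate, so the final vector of the corresponding chord from $x(\sigma)$ to $y$ has nonzero derivative at $\sigma=0$. The terminal pieces of these chords are then infinitely many chords of bounded length from $z$ to $y$, a contradiction. The argument for $Q$ is symmetric.
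\end{proof}

\subsection{Generic pairs}

\begin{prop}\label{prop:gen}
Let $M$ be unfocused. There is a residual set of pairs $(x,y)$ with $x\neq y$, called {\em generic}, which have the following properties.

\noindent (i) All chords from $x$ to $y$ are non-degenerate and connecting. Two distinct chords never share a tangent line.

\noindent (ii) Suppose that a family of at least two chords, finite or infinite, passes through a point $z_0\notin\{x,y\}$. Then there is a blocking map $z$ with $z(x,y)=z_0$ such that $P$ and $Q$ are invertible at $(x,y)$. Moreover, the branch of each chord in the family is carried by $z$ on some neighbourhood of $(x,y)$.
\end{prop}

\begin{proof}
We remove the diagonal and four meagre sets.

\vskip1mm
$\bullet$ The critical values of $\mathcal E$. They form a countable union of compact sets, of measure zero by Sard's theorem.

\vskip1mm
$\bullet$ The pairs lying on a complete geodesic $\R\to M$ which passes twice through one of the two points. Let $\iota$ be the injectivity radius. Let $A_T$ be the compact set of pairs $(\ga(0),\ga(t))$, where $\abs t\leq T$ and $\ga$ is a unit speed geodesic with $\ga(s)=\ga(0)$ for some $s\in[\iota,T]$. As $M$ is unfocused, $A_T$ meets each slice $\{x\}\times M$ in finitely many curves. Hence it has empty interior. We remove the sets $A_T$, $T\in\mathbb N$, and their images under the exchange of $x$ and $y$.

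Property (i) now holds. Indeed, two chords which share a tangent line lie on one complete geodesic, and this geodesic passes only once through $x$ and once through $y$.

\vskip1mm
$\bullet$ For each finite family of arcs, the set of pairs at which the arcs have a common point is closed in the intersection of their domains. We remove its relative boundary, which is nowhere dense.

\vskip1mm
$\bullet$ The sets given by Lemma~\ref{lem:inv}, for all blocking maps.

\vskip1mm
Let $(x,y)$ be a remaining pair, and consider a family as in (ii). For each chord, fix a parameter at which it passes through $z_0$, and a short arc around this parameter. The first two arcs have a common point for all nearby pairs, by the third removal. Their tangent lines are distinct, so this point is unique if the arcs are short enough. They therefore define a blocking map $z$ near $(x,y)$, and $P,Q$ are invertible at $(x,y)$ by the fourth removal.

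Apply the third removal to these two arcs together with any other one. It shows that the latter passes through $z(x',y')$ for all $(x',y')$ near $(x,y)$. A short arc is an embedded curve depending smoothly on the pair, so the time of passage is smooth.
\end{proof}

\section{Complexity and blocking for integrable flows}

Here we show that an integrable geodesic flow with the largest possible complexity index can be secure only if the metric is flat.

\subsection{Torus domains and their index}

A {\em torus domain} of dimension $k$ is an open subset of $SM$ with coordinates $(\theta,r)\in\T^k\times W$, where $W$ is an open ball in $\R^{2n-1-k}$, in which the geodesic vector field is $\om(r)\cdot\d_\theta$. Following \cite{M}, its {\em complexity index} is the maximal rank of $d\om$. Liouville tori give the case $k=n$. Superintegrable flows give domains with $k<n$.

Let $\alpha$ be the contact form of $SM$, so that $\alpha_v(\zeta)=\scal v{d\pi\,\zeta}$.

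\begin{lemma}\label{lem:action}
On a torus domain $\rk d\om\leq k-1$. Equality holds exactly where the map $\nu=\om/\abs\om:W\to S^{k-1}$ is a submersion.

If equality holds everywhere, then $d\alpha$ vanishes on the tori, so that $k\leq n$. Moreover there is a smooth map $I:W\to\R^k$ such that
\begin{equation}\label{eq:pair}
d\alpha(\zeta,a\cdot\d_\theta)=a\cdot dI(r)\rho
\end{equation}
for every $a\in\R^k$ and every tangent vector $\zeta$ whose $r$-component is $\rho$.
\end{lemma}

\begin{proof}
The average of $\alpha$ under the translations of $\T^k$ has the form $I(r)\cdot d\theta+\beta$, where $\beta$ is a form on $W$. The geodesic field $\om\cdot\d_\theta$ is the Reeb field of $\alpha$ and is translation invariant. Averaging the two Reeb equations gives $I\cdot\om=1$ and $\om\cdot dI=0$. Hence $I\cdot d\om=0$. So $d\om$ takes its values in a hyperplane transverse to $\om$, which proves the first two assertions.

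If $\nu$ is a submersion, the tori on which the flow is minimal are dense. On such a torus the function $d\alpha(a\cdot\d_\theta,a'\cdot\d_\theta)$ is flow invariant. It therefore equals its average, which is $0$. It follows that $d\alpha(\rho\cdot\d_r,a\cdot\d_\theta)$ is also flow invariant, so it equals its average $a\cdot dI(r)\rho$. Both identities extend to all tori by continuity.
\end{proof}

\begin{Def}
A {\em twist domain} is a torus domain on which $\rk d\om=k-1$ everywhere.
\end{Def}

Every torus domain of complexity index $k-1$ contains a twist domain. The main result of this section is the following. The dimension $k$ may vary from one domain to another.

\begin{thm}\label{thm:int}
Let $M$ be a secure closed Riemannian manifold. Assume one of the following conditions:

\noindent (a) the union of the twist domains is dense in $SM$;

\noindent (b) the metric is real analytic and there is at least one twist domain.

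\noindent Then $M$ is flat.
\end{thm}

For $n=2$ this is contained in Theorem~\ref{thm:surf}, whose proof does not use the present section. We therefore assume from now on, in this section, that $n\geq3$.

\subsection{Twist domains of index less than $n-1$}

\begin{prop}\label{prop:low}
If $SM$ contains a twist domain of dimension $k<n$, then $M$ is not unfocused, and so is not secure.
\end{prop}

\begin{proof}
Choose $r_0$ such that $\om(r_0)$ is proportional to an integer vector. The set $\T^k\times\nu^{-1}(\nu(r_0))$ is a manifold of dimension
$$
k+(2n-1-k)-(k-1)=2n-k>n .
$$
It consists of periodic vectors whose periods are locally bounded. The restriction of $\pi$ to it has constant rank on some open subset, so it has a fiber of positive dimension there. This gives infinitely many chords of bounded length from a point to itself.
\end{proof}

\subsection{Twist domains of index $n-1$}

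Fix a twist domain with $k=n$. For a point $\xi$ of the domain and $a\in\R^n$, let $E_\xi a$ be the component of $d\pi_\xi(a\cdot\d_\theta)$ orthogonal to $\xi$. Thus $E_\xi$ maps $\R^n$ to $\xi^\perp$ and vanishes on $\om$. We call $\xi$ {\em regular} when $E_\xi$ is onto.

Along an orbit, the fields $E_\xi a$ form an $(n-1)$-dimensional space of normal Jacobi fields. Their mutual Wronskians vanish, by Lemma~\ref{lem:action}. Such a space spans the normal bundle except at isolated times. So the regular points are open and dense in the domain.

Near a regular point, $(x,r)$ are coordinates on $SM$, with $x$ in a ball $X\subset M$ and $r$ in a ball $W_0\subset W$. We denote by $v(x,r)$ the corresponding unit vector and by $\Theta(x,r)\in\R^n$ a smooth lift of its angle. For fixed $x$, the map $r\mapsto v(x,r)$ is a local diffeomorphism into the sphere $S_xM$.

\begin{prop}\label{prop:sim}
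Let $M$ be unfocused, and let $(x,y)\in X\times X$ be generic and secure. Then there is a blocking map defined at $(x,y)$ for which $P$ and $Q$ are similarities at this pair, with ratios adding up to $1$.
\end{prop}

\begin{proof}
We first find an obstacle which serves an open set of tori. We then compare two expressions for its derivative.

\vskip2mm
{\bf 1. Choice of the obstacle.} Each solution $(r,\ell)$ of
$$
\ell\,\om(r)=m+\Theta(y,r)-\Theta(x,r),\qquad m\in\Z^n,\quad \ell>0,
$$
gives a chord from $x$ to $y$, with end vectors $v(x,r)$ and $v(y,r)$.

Fix $r_*\in W_0$, and let $m\to\infty$ with $m/\abs m\to\nu(r_*)$. The direction of the right-hand side then converges to the constant $\nu(r_*)$, in the $C^1$ topology near $r_*$. As $\nu$ is a local diffeomorphism, there are solutions with $r\to r_*$ and $\ell\to\infty$.

All these chords are connecting, so they meet a fixed finite set. For each point $z_0$ of this set which lies on infinitely many of them, let $z$ be the blocking map given by Proposition~\ref{prop:gen}. By Lemma~\ref{lem:carry}, each of these chords satisfies $w=\eps Pv/\abs{Pv}$ with $\eps=\pm1$.

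For each choice of $z_0$ and $\eps$, consider the set of limits of $r$ along sequences of such chords with $\ell\to\infty$. These finitely many closed sets cover $W_0$, so one of them contains a ball $W_1$. We fix the corresponding $z_0$, $z$ and $\eps$. For $r\in W_1$ we set
$$
v=v(x,r),\qquad u=v(y,r),\qquad w=\eps\,\frac{Pv}{\abs{Pv}}\in S_{z_0}M .
$$
Passing to the limit along a sequence of chords shows that $w$ lies on the torus $\T^n\times\{r\}$, and that $Qu$ is a multiple of $w$.

Let $\widehat P:v^\perp\to w^\perp$ and $\widehat Q:u^\perp\to w^\perp$ be the maps $P$ and $Q$ followed by the orthogonal projection. Both are invertible.

\vskip2mm
{\bf 2. The linear drift.} Fix $r\in W_1$ and a sequence of chords as above, with $r_i\to r$ and lengths $\ell_i\to\infty$. Let $t_i$ be their times of passage through $z_0$. We may assume that $t_i/\ell_i\to\la\in[0,1]$.

Let $\rho\in\R^{n-1}$. Consider the vector $\ell_i^{-1}\d_rv(x,r_i)\rho$, which is tangent to the fiber $S_xM$. Its $(\theta,r)$-components are $O(1/\ell_i)$, and its $r$-component is $\rho/\ell_i$. Its image by the flow at a time $t\leq\ell_i$ has components
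$$
\Big(\frac t{\ell_i}\,d\om(r_i)\rho+O(1/\ell_i),\ \rho/\ell_i\Big).
$$
Put $a=d\om(r)\rho$. The associated normal Jacobi fields satisfy
$$
J_i(0)=0,\qquad J_i(t_i)\to\la E_wa,\qquad J_i(\ell_i)\to E_ua .
$$
Because the index is $n-1$, the vector $a$ takes every value modulo $\om(r)$. So \eqref{eq:jac} gives the first of the identities
\begin{equation}\label{eq:drift}
\widehat QE_u=\la E_w,\qquad \widehat PE_v=(1-\la)E_w .
\end{equation}
The second is obtained in the same way from the fields which vanish at $y$. Since $E_u$ and $E_v$ are onto, we have $0<\la<1$.

\vskip2mm
{\bf 3. The symplectic pairing.} The vectors $\d_rv\,\rho$ and $\d_rw\,\rho$ are tangent to fibers of $\pi$, and both have $r$-component $\rho$. For a vector $\zeta'$ tangent to a fiber, $d\alpha(\zeta',\zeta)=\scal{\zeta'}{d\pi\,\zeta}$. Hence \eqref{eq:pair} gives
$$
\scal{\d_rv\,\rho}{E_va}=a\cdot dI(r)\rho=\scal{\d_rw\,\rho}{E_wa}.
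$$
By the definition of $w$ we have $\d_rw=\eps\widehat P\,\d_rv/\abs{Pv}$. Insert this and \eqref{eq:drift} in the right-hand side. The vectors $\d_rv\,\rho$ and $E_va$ range independently over $v^\perp$, so we obtain
\begin{equation}\label{eq:conf}
\scal{\widehat P\zeta}{\widehat P\zeta'}=\eps(1-\la)\abs{Pv}\,\scal\zeta{\zeta'},\qquad \zeta,\zeta'\in v^\perp .
\end{equation}
In particular $\eps=1$. In the same way, $\widehat Q$ is a similarity whose squared ratio is $\la\abs{Qu}$.

\vskip2mm
{\bf 4. Conclusion.} The adjoint of $\widehat P$ is the restriction of $P^*$ to $w^\perp$. By \eqref{eq:conf}, the quadratic form $\abs{P^*\zeta}^2$ is proportional to $\abs\zeta^2$ on each hyperplane $w^\perp$. These hyperplanes form an open family as $r$ varies in $W_1$.

Since $n\geq3$, any two of them share a nonzero vector, so the factor of proportionality is the same for all. Their union has interior points, so $P$ is a similarity. Its ratio $p$ satisfies $p^2=(1-\la)p$ by \eqref{eq:conf}, that is, $p=1-\la$. Likewise $Q$ is a similarity of ratio $\la$.
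\end{proof}

\subsection{Proof of Theorem \ref{thm:int}}

By Lemma~\ref{lem:focus} and Proposition~\ref{prop:low}, $M$ is unfocused and every twist domain has $k=n$. Take a regular point of such a domain, and a ball $X$ as above, as small as we like.

For each blocking map, consider the pairs at which $P$ and $Q$ are similarities with nonnegative ratios adding up to $1$. This set is closed in the domain of the map. By Proposition~\ref{prop:sim}, these countably many sets cover a residual subset of $X\times X$. So one of them contains a product of balls $X_1\times X_2\subset X\times X$. By Lemma~\ref{lem:inv}, we may assume that $P$ and $Q$ are invertible there.

For $y\in X_2$, the map $F=z(\cdot,y)$ is conformal, say $F^*g=e^{2f}g$. The difference between the Levi-Civita connections of $F^*g$ and $g$ takes the value
$$
2\,df(v)\,v-\abs v^2\,{\rm grad}\,f
$$
on $(v,v)$. By Lemma~\ref{lem:carry}, through each point of $X_1$ there are two geodesics, with distinct tangent lines, which $F$ maps into geodesics. So ${\rm grad}\,f$ is parallel to two independent vectors, and therefore vanishes. Thus $z(\cdot,y)$ is a local homothety, and so is $z(x,\cdot)$. At each pair of $X_1\times X_2$ their ratios are $1-\la$ and $\la$, with $0<\la<1$.

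Let $\kappa(x)$ be the largest absolute value of the sectional curvatures at $x$. We have proved that
$$
\kappa(z)=\frac{\kappa(x)}{(1-\la)^2}=\frac{\kappa(y)}{\la^2},
\qquad\hbox{hence}\qquad
\kappa(z)\geq4\min(\kappa(x),\kappa(y)).
$$

\vskip1mm
{\em Case (a).} Suppose that $\kappa_0=\max\kappa$ is positive. Regular points of twist domains are dense in $SM$, so we can choose $X$ inside $\{\kappa>\kappa_0/2\}$. Then $\kappa(z)>2\kappa_0$, which is absurd.

\vskip1mm
{\em Case (b).} An isometry between connected open subsets of two complete, simply connected, analytic Riemannian manifolds extends to a global isometry \cite[Ch.~VI, \S6]{KN}. Therefore $z(\cdot,y)$ gives a global homothety of the universal cover, of ratio $1-\la<1$. This yields $\kappa_0=\kappa_0/(1-\la)^2$, so $\kappa_0=0$. \qed

\section{Blocking on surfaces}

In dimension two there is only one direction transverse to a chord, and no integrability assumption is needed. We denote the Gauss curvature by $K$.

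\begin{thm}\label{thm:surf}
Let $M$ be a closed connected smooth Riemannian surface which is not flat. Then there are two points $x,y$ and a constant $c>0$ such that
$$
b_T(x,y)\geq cT\qquad\hbox{for all large }T,
$$
where the left-hand side may be infinite. Consequently a closed surface is secure if and only if it is flat, and its blocking index is either $0$ or at least $1$.

Moreover, if $M$ is unfocused, then $b_T(x,y)\geq\frac13\,n_T(x,y)$ for every $T$ and every generic pair with $dK(x)\neq0$.
\end{thm}

\subsection{Four concurrent chords}

We call a tensor $S$ of type $(1,2)$ {\em radial} if $S(v,v)$ is a multiple of $v$ for every vector $v$. Radial tensors form a linear space. It is stable under pull-backs, under differentiation with respect to a parameter, and hence under Lie derivatives.

Two connections have the same unparametrized geodesics exactly when their difference is radial. On a surface, $\det(v,S(v,v))$ is a binary cubic form in $v$. So $S$ is radial at a point as soon as $S(v,v)$ is parallel to $v$ for four distinct lines $\R v$.

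Let $\nabla$ be the Levi-Civita connection.

\begin{lemma}\label{lem:frame}
Let $\xi_1,\xi_2$ be a frame on an open disc of a Riemannian surface. Assume that for every constant linear combination $A$ of $\xi_1$ and $\xi_2$, the field $\nabla_AA$ is parallel to $A$ and the tensor $L_A\nabla$ is radial. Then $K$ is constant on the disc.
\end{lemma}

\begin{proof}
Let $D$ be the connection for which $\xi_1$ and $\xi_2$ are parallel. By the first assumption, $\nabla-D$ is radial. By the second, $L_AD$ is then radial for every constant combination $A$.

Write $[\xi_1,\xi_2]=p\,\xi_2-q\,\xi_1$, and let $\tau$ be the $1$-form with $\tau(\xi_1)=p$ and $\tau(\xi_2)=q$. Constant combinations $A,B$ satisfy $[A,B]=\tau(A)B-\tau(B)A$. Therefore
$$
(L_AD)(B,B)=-D_B[A,B]=-\big(B\cdot\tau(A)\big)B+\big(B\cdot\tau(B)\big)A .
$$
Taking $A$ independent of $B$ gives $B\cdot\tau(B)=0$ for every constant combination $B$. In other words
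$$
\xi_1p=0,\qquad \xi_2q=0,\qquad \xi_1q=-\xi_2p=:\mu .
$$
Apply the identity $[\xi_1,\xi_2]=p\,\xi_2-q\,\xi_1$ to the functions $p$ and $q$. This gives $\xi_1\mu=p\mu$ and $\xi_2\mu=q\mu$. Now apply it to $\mu$:
$$
2\mu^2=\xi_1(q\mu)-\xi_2(p\mu)=p\,q\mu-q\,p\mu=0 .
$$
So $\mu=0$. The functions $p$ and $q$ are constant, and the frame spans a two-dimensional Lie algebra.

Two frames with the same structure constants are locally equivalent. After a constant change of basis, there are therefore local coordinates $(s,t)$ in which
$$
(\xi_1,\xi_2)=(\d_s,\d_t)\qquad\hbox{or}\qquad(\xi_1,\xi_2)=(-s\,\d_s-t\,\d_t,\ \d_t),
$$
with $s\neq0$ in the second case. In both cases the orbits of all constant combinations are straight lines. These orbits are the geodesics of $D$, and so, up to parametrization, those of $\nabla$.

By Beltrami's theorem, a Riemannian metric whose geodesics are straight lines in a chart has constant curvature in that chart.
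\end{proof}

\begin{prop}\label{prop:four}
Let $M$ be an unfocused surface and let $(x_0,y_0)$ be a generic pair. If four distinct chords from $x_0$ to $y_0$ pass through a common point other than $x_0$ and $y_0$, then $K$ is constant near $x_0$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:gen}, a blocking map $z$ carries the four branches $\ga_1,\dots,\ga_4$ on a product of discs $X\times Y$ around $(x_0,y_0)$. We shrink the discs so that the following hold on $X\times Y$:
\begin{itemize}
\item $P$ and $Q$ are invertible, and the maps $F_y=z(\cdot,y)$ are embeddings of $X$;
\item the initial vectors $v_i$ span four distinct lines, and so do the final vectors $u_i$.
\end{itemize}
We construct a frame on $X$ to which Lemma~\ref{lem:frame} applies.

\vskip2mm
{\bf 1. The maps $F_y$ preserve geodesics.} Let $S_y=F_y^*\nabla-\nabla$. By Lemma~\ref{lem:carry}, the germ of $\ga_i(x,y)$ at $x$ is an unparametrized geodesic of both connections. So $S_y(v_i,v_i)$ is parallel to $v_i$ for $1\leq i\leq4$. Hence $S_y$ is radial on $X$, for every $y\in Y$.

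\vskip2mm
{\bf 2. The frame.} For $\eta\in T_{y_0}M$, define a vector field on $X$ by
$$
\xi_\eta(x)=P(x,y_0)^{-1}Q(x,y_0)\,\eta .
$$
The map $\eta\mapsto\xi_\eta(x)$ is a linear isomorphism for each $x$. The field $\xi_\eta$ is the derivative of $F_{y_0}^{-1}\circ F_y$ with respect to $y$, at $y_0$, in the direction $\eta$. Therefore
$$
\d_\eta S_y\big\vert_{y=y_0}=L_{\xi_\eta}(F_{y_0}^*\nabla)=L_{\xi_\eta}\nabla+L_{\xi_\eta}S_{y_0}.
$$
The left-hand side and the last term are radial. So $L_{\xi_\eta}\nabla$ is radial.

\vskip2mm
{\bf 3. The orbits of the frame are geodesics.} Fix $x\in X$ and an index $i$, and take $\eta=u_i(x,y_0)$. If $x'$ lies on the geodesic $\ga_i(x,y_0)$ near $x$, then $u_i(x',y_0)=\eta$. By Lemma~\ref{lem:carry}, the vectors $Q\eta$ and $Pv_i$ at $(x',y_0)$ are both multiples of $w_i$. So $\xi_\eta(x')$ is a multiple of $v_i(x',y_0)$.

The orbit of $\xi_\eta$ through $x$ is thus an unparametrized geodesic. The binary cubic form
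$$
\eta\longmapsto\det\big(\xi_\eta,\nabla_{\xi_\eta}\xi_\eta\big)(x)
$$
therefore vanishes on the four distinct lines $\R\,u_i(x,y_0)$. So it vanishes identically, for every $x\in X$.

Both assumptions of Lemma~\ref{lem:frame} hold for the fields associated with a basis of $T_{y_0}M$. Hence $K$ is constant on $X$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:surf}}

If $M$ is not unfocused, Lemma~\ref{lem:focus} gives a pair for which $b_T=\infty$ for all large $T$. This covers constant positive curvature, where all the geodesics issued from a point return to it. Assume now that $M$ is unfocused. Two cases remain.

\vskip2mm
$\bullet$ {\bf Non-constant curvature.} The set $\{dK\neq0\}$ is open and nonempty, so there are generic pairs $(x,y)$ with $dK(x)\neq0$. For such a pair all chords are connecting. By Proposition~\ref{prop:four}, no point other than $x$ and $y$ lies on more than three of them. Hence
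$$
b_T(x,y)\geq\tfrac13\,n_T(x,y).
$$

It remains to recall that $n_T(x,y)$ grows at least linearly. If $\pi_1(M)$ is infinite, take a shortest chord in each homotopy class of paths. The claim follows because an infinite finitely generated group has at least linear growth.

If $\pi_1(M)$ is finite, lift the pair to the sphere. We use a theorem of Gromov \cite{G} (see also \cite[Ch.~5]{P}). For a closed simply connected manifold $N$, there is a constant $C$ such that every non-conjugate pair satisfies
$$
n_{Cj}\geq\sum_{i<j}\dim H_i(\Omega N;\R)\qquad\hbox{for all }j\geq1,
$$
where $\Omega N$ is the based loop space. For $N=S^2$ every term of the sum equals $1$.

\vskip2mm
$\bullet$ {\bf Constant negative curvature.} This case is known \cite{BuG,GS,LS}; we recall the argument. Normalize the metric so that $K=-1$. Comparison of areas in the hyperbolic plane gives constants $c,C>0$ such that $ce^T\leq n_T\leq Ce^T$ for all pairs and all large $T$.

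Let $(x,y)$ be generic. A chord of length at most $T$ through a point $z$ is determined by the shorter of its two pieces, which has length at most $T/2$. So $z$ blocks at most $2Ce^{T/2}$ such chords. Therefore $b_T(x,y)\geq (c/2C)\,e^{T/2}$.

\vskip2mm
This proves the lower bound for every non-flat surface. Flat surfaces are secure \cite{GS}, so their blocking index is $0$, and the proof is complete. \qed

\end{document}
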